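\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sP}{\mathscr P}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sR}{\mathscr R}
\newcommand{\gM}{\mathfrak M}
\newcommand{\Mg}{\overline{\mathcal M}_g}
\newcommand{\gquot}{/\!\!/}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
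\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[GIT versus Baily--Borel in arbitrary degree]{GIT versus Baily--Borel compactification for polarized $K3$ surfaces of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laza and O'Grady showed that, for hyperelliptic quartic $K3$ surfaces, a variation of GIT connects the classical GIT moduli space to the Baily--Borel compactification. We construct such a variation for polarized $K3$ surfaces of every degree. The new ingredient is the covariant that records the Jacobians of the hyperplane sections of a $K3$ surface. We prove that its GIT quotient is the Baily--Borel compactification. An adjacent chamber gives a projective moduli space of semi-log-canonical surfaces, which does not depend on the power of the polarization used for the embedding.
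\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Let $\sF$ be the moduli space of primitively polarized complex $K3$ surfaces of degree $2d$, with $ADE$ singularities allowed. Hodge theory gives the Baily--Borel compactification $\sF^*$, on which the Hodge bundle $\lambda$ is ample. Each power of the polarization gives a Chow variety, and hence a GIT model. The two constructions were first compared by Shah \cite{Shah} and Looijenga \cite{Loo}, in degree $2$.

Laza and O'Grady \cite{LO1} proposed to join the two sides by a one-parameter family of models. In \cite{LO2} they did this for hyperelliptic quartics, by a variation of GIT (VGIT) for $(2,4)$ curves in $\PP^3$. Their picture has three features. The Baily--Borel compactification is itself a GIT quotient. The period map factors into finitely many wall crossings. The model next to $\sF^*$ parametrizes semi-log-canonical (slc) surfaces.

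Ascher, DeVleming and Liu \cite{ADL} later treated all quartics, using K-moduli of pairs. Modular descriptions of Baily--Borel compactifications are also known in degree $2$ and for $K3$ surfaces with a non-symplectic automorphism \cite{ABB,BL}. All of these results use a Fano variety which contains the surface or is covered by it. In arbitrary degree, Alexeev and Engel \cite{AE} compactify $\sF$ by stable pairs, after choosing a divisor on each surface. On the GIT side, smooth $K3$ surfaces are asymptotically Chow stable \cite{Don}, and Li \cite{Li} has recently treated the $ADE$ case. Laza and O'Grady also raised the question of how the GIT models behave as the power of the polarization grows \cite[Introduction]{LO1}.

We show that the three features above are present in every degree, and that the model next to $\sF^*$ is the same for all powers of the polarization.

\subsection{The main result}
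Fix $d\ge1$ and $\nu\ge1$, with $\nu\ge3$ if $d=1$. Put
\[
N=d\nu^2+2,\qquad g=N-1,\qquad G=\SL(N).
\]
Let $U$ be the open subset of the Hilbert scheme of $\PP^{N-1}$ parametrizing smooth $K3$ surfaces $X$ embedded by the complete linear system of $M=L^{\nu}$, where $L$ is primitive and $L^2=2d$. It is smooth and irreducible, and $\sF^\circ=U/G$ is open and dense in $\sF$.

The hyperplane sections of $X\in U$ define a rational map $|M|\dashrightarrow\Mg$. Pulling back the sections of a large power of the Hodge class $\lambda_g$, or of the class $\kappa$, gives polynomials on $H^0(X,M)$. We obtain equivariant morphisms
\[
J_\lambda\colon U\to\PP_\lambda,\qquad J_\kappa\colon U\to\PP_\kappa
\]
to projectivized representations of $G$; see Subsection \ref{ss:cov}. For example, when $X$ is a quartic, $J_\lambda(X)$ consists of the contravariants of $X$ attached to Siegel modular forms of genus $3$. Let $\sP$ be the normalization of the closure of $U$ in $\PP_\lambda\times\PP_\kappa\times\Chow$. Let $\eta,\xi,\zeta$ be the polarizations pulled back from the three factors.

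A \emph{Calabi--Yau model} of a one-parameter degeneration of $(X,L)$ has slc central fiber, trivial canonical bundle, and an ample line bundle extending $L$ itself (Definition \ref{def:cy}). Such models are far from unique. They are compared by the Farkas--Rim\'anyi class $\gamma=\pi_*\bigl(L^3-\frac d4c_2\cdot L\bigr)$ of \cite{FR}; see \eqref{eq:gamma}.

\begin{theorem}\label{thm:main}
For all $d$ and $\nu$ as above, the following hold.
\begin{itemize}
\item[i)] For every $X\in U$ the point $J_\lambda(X)$ is stable. The period map extends to an isomorphism
\[
\sP\gquot_{\eta}G\cong\sF^*.
\]
\item[ii)] The projective variety $\wh\sF=\sP\gquot_{\eta+\epsilon\xi}G$, for $0<\epsilon\ll1$, depends on neither $\epsilon$ nor $\nu$. It has a morphism to $\sF^*$ which is an isomorphism over $\sF$.
\item[iii)] After a finite base change, every degeneration has a Calabi--Yau model minimizing $\gamma$. For every $\nu$, these models give exactly the semistable limits for $\eta+\epsilon\xi$. If $\nu\ge13$, the semistable locus is an open subset of the normalization of the closure of $U$ in the Hilbert scheme. It parametrizes the central fibers of these models, and $\wh\sF$ is its good quotient.
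\item[iv)] Suppose that a general $X\in U$ is Chow stable; this holds for quartics, and for every $d$ when $\nu\gg0$. For $\theta\in[0,1]\cap\QQ$ let $\gM(\theta)$ be the quotient of $\sP$ with respect to $(1-\theta)\zeta+\theta(\eta+\epsilon\xi)$. Then $\gM(0)$ is the normalized Chow quotient. There are finitely many critical values $0=\theta_0<\dots<\theta_r=1$, between which $\gM(\theta)$ is constant, and the period map factors as
\[
\xymatrix@C=.5em@R=1.4em{
&\gM(\theta_0,\theta_1)\ar[dl]\ar[dr]\ar@{<-->}[rr]&&\cdots\ar[dl]\ar@{<-->}[rr]&&\gM(\theta_{r-1},\theta_r)\ar[dr]\\
\gM(0)&&\gM(\theta_1)&&&&\wh\sF\ar[rr]&&\sF^*.}
\]
The solid arrows are projective birational morphisms. If $\nu\ge13$, then $\gM(\theta_{r-1},\theta_r)=\wh\sF$.
\end{itemize}
\end{theorem}

Thus a degeneration of polarized $K3$ surfaces has a slc limit which is canonical up to GIT equivalence, and no auxiliary divisor is needed to define it. We also show that a Chow semistable limit which is slc with trivial canonical bundle must be this limit, whatever $\nu$ is (Corollary \ref{cor:chow}).

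\begin{remark}
Adding a large multiple of the Hodge bundle to a Hilbert polarization is Viehweg's method for proving quasi-projectivity \cite{Vie}. The covariant $J_\lambda$ extends the Hodge bundle to a semiample class on a \emph{projective} parameter space, in a way that destabilizes the bad limits. Pulling $\lambda$ back from $\sF^*$ to the graph of the period map would destabilize nothing. Our only positivity input is the semiampleness of $\lambda_g$ and $\kappa$ on $\Mg$. For the semiampleness of the Hodge bundle of Calabi--Yau varieties in general, see \cite{BFMT}.
\end{remark}

\begin{remark}
In contrast to \cite{LO2,ADL}, we do not compute the critical values or the centers of the wall crossings. We also do not prove that $\gM(0)=\wh\sF$ for $\nu\gg0$; see Section \ref{sec:chow}.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:deg} collects facts on degenerations. In Section \ref{sec:vgit} we define the covariants and set up the VGIT. We test semistability by minimizing heights, as in \cite{Zha,WX}. In Section \ref{sec:eta} we identify the height of $J_\lambda$ with the colength of an adjoint linear system. This shows that its minimizers are the Calabi--Yau models of $(X,L^\nu)$. In Section \ref{sec:xi} we show that a model which further minimizes the height of $J_\kappa$ is the $\nu$-th power of a model of $(X,L)$. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:chow} returns to the Chow quotients.

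\section{Degenerations of polarized $K3$ surfaces}\label{sec:deg}
\subsection{The skeleton}
Let $O$ be the local ring of a smooth complex curve at a closed point, $K$ its fraction field, and $t$ a uniformizer. We make finite base changes without further notice. Valuations are normalized by $v(t)=1$ and lengths are divided by the ramification index, so $t^x$ makes sense for $x\in\QQ$. For lattices $\Lambda,\Lambda'$ in a $K$-vector space, $[\Lambda:\Lambda']$ is the relative index; it is the length of $\Lambda/\Lambda'$ if $\Lambda'\subset\Lambda$.

Let $X$ be a smooth $K3$ surface over $K$ and $M$ an ample line bundle on it. Let $\sY$ be a projective semistable model, with central fiber $\sum Y_i$. Write
\begin{equation}\label{eq:omega}
H^0(\sY,\omega_{\sY/O})=O\cdot\Omega,\qquad \operatorname{div}\Omega=\sum A_iY_i.
\end{equation}
The $A_i$ are non-negative integers, and their minimum is $0$. The lattice $O\cdot\Omega$ is the canonical extension of the Hodge bundle. Hence it is the pull-back of $\lambda$ under $\Spec O\to\sF^*$ \cite{Mum2}.

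The \emph{essential skeleton} $\Sk$ consists of the monomial valuations in the faces of the dual complex of $\sY$ spanned by the $Y_i$ with $A_i=0$. It does not depend on $\sY$, and is unchanged by further base change \cite{MN,NX}.

Let $v\in\Sk$ and $s\in H^0(X,M)$. If $\sM$ extends $M$ to a model, we write $v_\sM(s)$ for the value of $v$ on $s$ in a local trivialization of $\sM$. If $\Lambda\subset H^0(X,M)$ is a lattice with basis $s_i$, we put $v_\Lambda(s)=\max_iv(s/s_i)$. A \emph{general} element of $\Lambda$ is one whose reduction is general in $\Lambda/t\Lambda$. Resolving the base ideal of $\Lambda$ shows that
\begin{equation}\label{eq:general}
v_\Lambda(\tau)=0\quad\text{for general $\tau\in\Lambda$ and all $v\in\Sk$.}
\end{equation}

\subsection{Calabi--Yau models}
The \emph{strata} of a slc surface are its irreducible components and its log canonical (lc) centers.

\begin{definition}\label{def:cy}
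A \emph{Calabi--Yau model} of $(X,M)$ is a flat projective model $\sX/O$, with an ample line bundle $\sM$ extending $M$, such that the central fiber $X_0$ is slc, $\omega_{\sX/O}$ is trivial, and some section of $\sM$ vanishes identically on no stratum of $X_0$.
\end{definition}

This notion is preserved by base change and by taking powers of $\sM$. The threefold $\sX$ has canonical singularities, $\Omega$ generates $\omega_{\sX/O}$, and $\Sk$ is the set of lc places of $(\sX,X_0)$. So $\Sk$ contains the components of $X_0$, and the center of any $v\in\Sk$ is a stratum. Consequently
\begin{equation}\label{eq:sections}
H^0(\sX,\sM^k)=\{s\in H^0(X,M^k)\mid v_{\sM^k}(s)\ge0\text{ for all }v\in\Sk\},
\end{equation}
and $v_\sM=v_\Lambda$ on $\Sk$ for $\Lambda=H^0(\sX,\sM)$.

We use the following facts from \cite[Theorems 1.8, 1.11, 1.13]{Fuj}. Let $(X_0,\Delta)$ be a projective slc pair, $Z$ a (possibly empty) union of its strata, and $M_0$ a line bundle with $M_0-K_{X_0}-\Delta$ ample. Then $Z$ is seminormal and
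\begin{equation}\label{eq:vanishing}
H^i(X_0,M_0\otimes I_Z)=0\qquad(i>0).
\end{equation}
Moreover, intersections of unions of strata are reduced unions of strata, and a stratum is normal away from the smaller strata \cite[Chapters 4, 7]{Kol}.

The next result says that divisor models and their stable models exist. See \cite{SB}, \cite[Theorem 2.11]{Laz}, \cite[Theorem 3.12]{AET}, and the summary in \cite[Section 3.2]{AE}.

\begin{theorem}\label{thm:divmodel}
Let $0\ne\tau\in H^0(X,M)$. There is a Calabi--Yau model $(\sX,\sM)$ with $v_\sM(\tau)=0$ for all $v\in\Sk$. Moreover $\sM^4$ is globally generated.
\end{theorem}

By \eqref{eq:sections}, every Calabi--Yau model arises in this way. The following lemma is proved by the usual threshold argument for ladders, cf.\ \cite{Amb}.

\begin{lemma}\label{lem:stable}
Let $(\sX,\sM)$ be a Calabi--Yau model. A general section of $\sM$ cuts out a family of stable curves $\sR\to\Spec O$.
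\end{lemma}
\begin{proof}
Let $M_0=\sM|_{X_0}$ and let $R\in|M_0|$ be general. It contains no stratum, so the log canonical threshold $c$ of $R$ is positive. Suppose that $c<1$. Let $W$ be minimal among the lc centers of $(X_0,cR)$ contained in $R$. By Bertini's theorem, $W$ lies in the base locus of $|M_0|$.

Now $W$ is a point or a smooth curve. In the second case $W$ is not a stratum of $X_0$, so it has coefficient $1$ in $cR$. Adjunction then gives $M_0\cdot W>cR\cdot W\ge2g(W)-2$. In both cases $H^0(W,M_0)\neq0$. By \eqref{eq:vanishing} these sections lift to $X_0$, a contradiction.

Hence $(X_0,R)$ is slc. So $R$ is nodal and connected, and $\omega_R=M_0|_R$ is ample.
\end{proof}

\subsection{The invariant $\gamma$}
Let $(\sX,\sM)$ and $(\sX',\sM')$ be Calabi--Yau models of $(X,M)$. Then
\begin{equation}\label{eq:index}
[H^0(\sM^k):H^0(\sM'^k)]=\alpha k^3+\beta k\quad(k\ge1),\qquad 6\alpha=\sM^3-\sM'^3,
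\end{equation}
where the difference of intersection numbers is computed on a common resolution. This is Riemann--Roch on that resolution, together with \eqref{eq:vanishing}. There is no quadratic term, because $\operatorname{div}\Omega$ is exceptional over both models.

For Calabi--Yau models $\sL,\sL'$ of $(X,L)$, with $L^2=2d$, we put
\begin{equation}\label{eq:gamma}
\gamma(\sL)-\gamma(\sL')=6\alpha-3d\beta.
\end{equation}
This defines $\gamma$ up to an additive constant.

Similarly, let $\pi\colon(\sX,\sL)\to C$ be a family over a complete curve which is a Calabi--Yau model at every point. Riemann--Roch gives a number $b$ with
\begin{equation}\label{eq:grr}
\deg\pi_*\sL^m=\tfrac16m^3\sL^3-\left(\tfrac12dm^2+1\right)\deg\lambda+bm\qquad(m\geq1),
\end{equation}
and we put $\gamma(\sX/C)=\sL^3-3db$. For a smooth family $12b=c_2\cdot\sL$, so this is the degree of the class $\gamma$.

\section{GIT for the hyperplane sections}\label{sec:vgit}
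From now on $M=L^\nu$, so that $M^2=2N-4$.

\subsection{Two covariants}\label{ss:cov}
The class $\kappa$ is ample on $\Mg$ \cite{CH}. The class $\lambda_g$ is the pull-back of the ample class on the Satake compactification, to which the Torelli map extends \cite{Nam}. Choose $m$ so divisible that $m\kappa$ is globally generated and the Siegel modular forms of weight $m$ embed the Satake compactification.

Let $X\in U$ and $V=H^0(X,M)$. Let $\Omega$ be a non-zero $2$-form, and let $R_\tau$ be the divisor of $0\ne\tau\in V$. Adjunction gives isomorphisms
\begin{equation}\label{eq:res}
M|_{R_\tau}\cong\omega_{R_\tau},\qquad V/\langle\tau\rangle\cong H^0(R_\tau,\omega_{R_\tau}),\qquad s\mapsto\operatorname{Res}(s\Omega/\tau).
\end{equation}
Let $X$ and $\tau$ vary, and write $\langle M,M,M\rangle$ for the Deligne pairing on $U$. The dualizing sheaf of the universal hyperplane section over $U\times|M|$ is $M\otimes\lambda\otimes\cO_{|M|}(1)$. Hence, $G$-equivariantly,
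\begin{equation}\label{eq:classes}
\lambda_g=\lambda^{g}\boxtimes\cO(N),\qquad \kappa=\bigl(\langle M,M,M\rangle\otimes\lambda^{2M^2}\bigr)\boxtimes\cO(3M^2).
\end{equation}

The dual variety $X^\vee$ is an irreducible hypersurface, and its general point is a curve with one node. So $R_\tau$ is stable outside a subset of $|M|$ of codimension at least $2$. Therefore every section of $m\lambda_g$ or $m\kappa$ on $\Mg$ pulls back to a regular section on $U\times|M|$. This defines the equivariant morphisms
\begin{align*}
J_\lambda\colon U&\longrightarrow\PP_\lambda=\PP\bigl(H^0(\Mg,m\lambda_g)^\vee\otimes\Sym^{mN}V^\vee\bigr),\\
J_\kappa\colon U&\longrightarrow\PP_\kappa=\PP\bigl(H^0(\Mg,m\kappa)^\vee\otimes\Sym^{3mM^2}V^\vee\bigr),
\end{align*}
where $\PP$ denotes the space of lines. We normalize $\eta=\frac1{mg}\cO_{\PP_\lambda}(1)$ and $\xi=\frac1m\cO_{\PP_\kappa}(1)$, and let $\zeta$ be the Chow polarization. On $U$ we then have
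\begin{equation}\label{eq:relation}
\eta=\lambda,\qquad\zeta=\langle M,M,M\rangle,\qquad\xi=\zeta+2M^2\eta.
\end{equation}

\begin{lemma}\label{lem:inj}
The map $J_\lambda$ is injective.
\end{lemma}
\begin{proof}
The point $J_\lambda(X)$ determines the rational map from $|M|$ to the Satake compactification. The node of a general tangent hyperplane section is non-separating, since a separating node is a base point of the canonical system. So $X^\vee$ is the unique divisor mapped to the boundary. By biduality it determines $X$.
\end{proof}

\subsection{Set up of the VGIT}
A non-zero combination $H$ of $\eta,\xi,\zeta$ with non-negative rational coefficients is semiample on $\sP$. We put $\sP\gquot_HG=\Proj R(\sP,H)^G$. This is the usual GIT quotient of the normal variety $\Proj R(\sP,H)$.

The multigraded ring of invariants is finitely generated. Hence the cone of such $H$ is a union of finitely many rational polyhedral cones, on whose relative interiors the semistable locus and the quotient are constant. Passing from a cone to a face enlarges the semistable locus and gives a morphism of quotients \cite{Tha,DH}.

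Let $X\in U(K)$. A basis of a lattice $\Lambda\subset H^0(X,M)$ gives a $K$-point of $U$. Its limit in $\sP$ is the \emph{reduction} of $\Lambda$, well defined modulo $G$. Rescale $\Lambda$ so that $\det\Lambda$ is a fixed lattice, and evaluate the covariants in such a basis, using fixed generators of the $K$-lines in \eqref{eq:relation}. For $\lambda$ we use the generator $\Omega$ of \eqref{eq:omega}. The \emph{heights} $h_\eta(\Lambda),h_\xi(\Lambda),h_\zeta(\Lambda)$ are the logarithms of the largest absolute values of the coordinates of the three covariants, divided by $mg$, $m$ and $1$. Here $|t|=e^{-1}$. We define $h_H$ by linearity.

We need two standard properties.
\begin{enumerate}
\item[(H1)] The height of $\bigoplus_iO\,t^{-xw_i}s_i$ is a convex function of $x$. Indeed it is a maximum of affine functions.
\item[(H2)] If $X$ is $H$-semistable, then $h_H$ attains its minimum over all lattices and all base changes. A lattice is a minimizer if and only if its reduction is $H$-semistable.
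\end{enumerate}
For (H2), note that the value of an invariant form does not depend on $\Lambda$. It is bounded by the corresponding power of the largest coordinate, and equality holds for some invariant exactly when the reduction is semistable. A semistable reduction exists by \cite[Lemma 5.3]{Mum1}.

Let $\tau\in\Lambda$ be general, and let $\Lambda_\tau\subset H^0(R_\tau,\omega)$ be the lattice of forms which are regular on the stable model of $R_\tau$. Using \eqref{eq:res}, define
\[
\ell(\Lambda)=[\Lambda_\tau:\Lambda/O\tau].
\]

\begin{lemma}\label{lem:heights}
We have $h_\eta=\ell/g$. If $\Lambda=H^0(\sM)$ for a Calabi--Yau model $\sM$, then $\ell(\Lambda)=0$. If $\Lambda'=H^0(\sM')$ comes from a second one, then
\begin{equation}\label{eq:hxi}
h_\xi(\Lambda)-h_\xi(\Lambda')=\sM^3-\sM'^3-\frac{3M^2}N[\Lambda:\Lambda'].
\end{equation}
In particular, for Calabi--Yau models $\sL$ of $(X,L)$,
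\begin{equation}\label{eq:hgamma}
h_\xi\bigl(H^0(\sL^\nu)\bigr)=\frac{2\nu^3}N\gamma(\sL)+\mathrm{const}.
\end{equation}
\end{lemma}
\begin{proof}
The largest coefficient of a polynomial has the same absolute value as its value at a general $\tau\in\Lambda$. The sections of $m\lambda_g$ generate $(\det\Lambda_\tau)^m$. So, in terms of a generator of $\det(\Lambda/O\tau)^m$, their largest absolute value is $e^{m\ell(\Lambda)}$. This proves the first claim.

For a Calabi--Yau model, the divisor $\sR$ of $\tau$ is the stable model of $R_\tau$, by Lemma \ref{lem:stable}. Since $H^1(\sX,\cO)=0$, the isomorphisms \eqref{eq:res} hold over $O$. Thus $\ell(\Lambda)=0$, and the lattice generated by the sections of $m\kappa$ is $\langle\sM,\sM,\sM\rangle^m$. This gives \eqref{eq:hxi}, where the last term accounts for rescaling $\Lambda$. Substituting \eqref{eq:index} gives \eqref{eq:hgamma}.
\end{proof}

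The proof also shows that the reduction of $H^0(\sM)$ in $\PP_\lambda\times\PP_\kappa$ is obtained by applying the construction of Subsection \ref{ss:cov} to the central fiber.

\section{The stability analysis for $\eta$}\label{sec:eta}

\begin{proposition}\label{prop:eta}
Let $X\in U(K)$, and let $\Lambda\subset H^0(X,M)$ be a lattice. Then $\ell(\Lambda)\ge0$. Equality holds if and only if $\Lambda=H^0(\sM)$ for a Calabi--Yau model of $(X,M)$.
\end{proposition}
\begin{proof}
Choose a semistable model $\sY$ on which $\Lambda$ generates a line bundle $\mathscr N$, and keep the notation \eqref{eq:omega}. By Bertini's theorem, the divisor $\sR\subset\sY$ of a general $\tau\in\Lambda$ is transversal to all strata of the central fiber. So $\sR$ is a semistable model of $R_\tau$, and $\Lambda_\tau=H^0(\sR,\omega_{\sR/O})$.

The module $H^1(\sY,\omega_{\sY/O})$ is torsion free and of rank $0$, hence zero. The sequence
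\[
0\to\omega_{\sY/O}\to\omega_{\sY/O}\otimes\mathscr N\to\omega_{\sR/O}\to0
\]
therefore gives $\Lambda_\tau=\Lambda^{\rm ad}/O\tau$, where
\[
\Lambda^{\rm ad}=\{s\in H^0(X,M)\mid\ord_{Y_i}s\ge-A_i\text{ for all }i\}.
\]
Here orders are those of sections of $\mathscr N$. Since $\Lambda\subset\Lambda^{\rm ad}$, we get $\ell(\Lambda)=[\Lambda^{\rm ad}:\Lambda]\ge0$.

Suppose that $\ell(\Lambda)=0$. We claim that
\begin{equation}\label{eq:skeletal}
\Lambda=\{s\mid v_\Lambda(s)\ge0\text{ for all }v\in\Sk\}.
\end{equation}
Otherwise the right side contains an element $s\notin\Lambda$ with $ts\in\Lambda$, where $t$ is a uniformizer of the current base. Then $\ord_{Y_i}s\ge0$ if $A_i=0$, and $\ord_{Y_i}s\ge-1\ge-A_i$ for the other $i$. So $s\in\Lambda^{\rm ad}\setminus\Lambda$, a contradiction. The same argument applies after any base change.

Now apply Theorem \ref{thm:divmodel} to a general $\tau\in\Lambda$. By \eqref{eq:general}, the resulting model has $v_\sM=v_\Lambda$ on $\Sk$. Comparing \eqref{eq:sections} with \eqref{eq:skeletal} gives $\Lambda=H^0(\sM)$. The converse is contained in Lemma \ref{lem:heights}.
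\end{proof}

\begin{corollary}\label{cor:stable}
For every $X\in U$, the point $J_\lambda(X)$ is stable. For every $X\in U(K)$, the minimum of $h_\eta$ is $0$.
\end{corollary}
\begin{proof}
For the constant family with fiber $X$, the skeleton is a single point. So the lattices with $\ell=0$ are the multiples of $V\otimes O$. A non-trivial one-parameter subgroup of $G$ carries $V\otimes O$ to a lattice which is not such a multiple. Its height is therefore positive, and it is a positive multiple of the Hilbert--Mumford index. This proves stability. The second claim follows from Proposition \ref{prop:eta} and Theorem \ref{thm:divmodel}.
\end{proof}

\section{The stability analysis for $\eta+\epsilon\xi$}\label{sec:xi}
\subsection{Statement and structure of the argument}
The central fiber of a Calabi--Yau model of $(X,L^\nu)$ may have many components of small degree, and $L$ need not extend to a line bundle on the model. This does not happen for a minimizer.

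\begin{theorem}\label{thm:level}
Let $X\in U(K)$. Suppose that $\Lambda$ minimizes $h_\xi$ among the lattices with $\ell=0$. Then $\Lambda=H^0(\sL^\nu)$ for a Calabi--Yau model $\sL$ of $(X,L)$.
\end{theorem}

The proof has three steps.

\smallskip\noindent{\bf Step (1)}: We round $\Lambda$ down to a model $\sL$ of $(X,L)$. The difference between $\Lambda$ and $H^0(\sL^\nu)$ is a filtration on the central fiber of $\sL$. It is supported on surfaces of minimal degree and elliptic scrolls.

\smallskip\noindent{\bf Step (2)}: On these surfaces the total weight of the filtration is at most its volume. The basic case is a lattice point count on a triangle.

\smallskip\noindent{\bf Step (3)}: The volume bounds from below the growth of $\sM^3$ along the segment from $H^0(\sL^\nu)$ to $\Lambda$. Since $M^2<2N$, the height increases along this segment.

\subsection{Surfaces of minimal degree}
Let $S$ be a projectively normal surface and $M=\cO_S(\nu)$. A \emph{filtration} $F$ of $H^0(S,M)$ will be a decreasing, left continuous family of subspaces $F^x$, $x\ge0$, which is the whole space for $x=0$ and is zero for large $x$. It generates filtrations $F_k$ of $H^0(S,M^k)$, and we put
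\[
\vol(F)=\lim_{k\to\infty}k^{-3}\int_0^\infty\dim F_k^x\,dx.
\]
Up to a positive constant this is the unnormalized weight of the Chow form \cite[Section 2]{Mum1}. It is additive over the components of $S$, and does not increase under flat specialization of $(S,F)$.

Now let $S\subset\PP^{\delta+1}$ be a non-degenerate irreducible surface of degree $\delta$. Thus $S$ is a plane, a Veronese surface, or a rational normal scroll, possibly a cone. By a \emph{cycle} on $S$ we mean the image $D$ of a singular nodal anticanonical curve on the minimal resolution of $S$. The images of the nodes are the \emph{corners} of $D$. Each line in $D$ contains two corners. Let $B(D)$ be the union of the corners and of the components of $D$ which are not lines. For a subspace $W\subset H^0(S,M)$, let $W(-D)$ consist of its sections vanishing on $D$, and put
\[
\rho(W)=\tfrac12\bigl(\dim W+\dim W(-D)\bigr)=\dim W(-D)+\tfrac12\rk(W|_D).
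\]

\begin{lemma}\label{lem:mindeg}
If $F^x$ vanishes on $B(D)$ for all $x>0$, then $\int_0^\infty\rho(F^x)\,dx\le\vol(F)$.
\end{lemma}
\begin{proof}
Under a flat degeneration of $(S,D,F)$ the left side does not decrease and the right side does not increase. The limit of $F^x$ vanishes on the limit of $B(D)$.

\emph{The triangle.} Let $S=\PP^2$ and let $D$ be the coordinate triangle. Using the torus, we may assume that $F$ is monomial. It is given by weights $u(p)\ge0$ at the lattice points of the triangle of side $\nu$, and $u$ vanishes at the three vertices. The left side is
\[
\sum_{p\text{ interior}}u(p)+\frac12\sum_{p\text{ on the boundary}}u(p).
\]
Cut the triangle into $\nu^2$ unimodular triangles with sides parallel to its own. Each interior point lies in six of them, and each boundary point other than a vertex lies in three. So the displayed sum is the integral of the piecewise linear interpolation of $u$. Multiplying monomials at the vertices of each small triangle shows that this integral is at most $\vol(F)$.

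\emph{The general case.} Suppose first that the only corner is the vertex of a cone. Then $D$ is an irreducible curve with a node at the vertex, and $B(D)=D$. The action of $\mathbb G_m$ on the cone degenerates $D$ to a toric cycle, on which the limit of $F^x$ vanishes. We may therefore assume that some corner $p$ is a smooth point of $S$.

Degenerate by the one-parameter subgroup which fixes $p$ and moves every other point to its projection from $p$ in a hyperplane. Let $P$ be the tangent plane at $p$, and $e$ its intersection with the hyperplane. Let $l_1,l_2\subset P$ be the tangent lines to the branches of $D$ at $p$.

The limit of $B(D)$ contains the three vertices of the triangle $D_P=l_1+l_2+e$. Indeed, if the $i$-th branch does not lie on a line of $D$, this limit contains $l_i$. If it does lie on a line, the other corner of that line tends to $l_i\cap e$. When $\delta=1$ the limit of $(S,D)$ is $(P,D_P)$, and we are done.

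When $\delta\ge2$, the limit of $S$ is $S'\cup P$, where the projection $S'$ has minimal degree $\delta-1$ and $S'\cap P=e$. The Hilbert functions agree, so this is the flat limit. The projection of $D$ and the line $e$ form a cycle $D'$ on $S'$, and $B(D')$ lies in the limit of $B(D)$. The limit $D_0$ of $D$ contains $(D'-e)\cup l_1\cup l_2$.

Let $W\subset H^0(S'\cup P,M)$ have images $W'$ on $S'$ and $W_P$ on $P$. Then
\begin{align*}
\dim W&\le\dim W'+\dim W_P(-e),\\
\dim W(-D_0)&\le\dim W'(-D')+\dim W_P(-l_1-l_2),\\
\dim W_P(-e)+\dim W_P(-l_1-l_2)&\le\dim W_P+\dim W_P(-D_P).
\end{align*}
Hence $\rho(W)\le\rho(W')+\rho(W_P)$. The lemma follows by induction on $\delta$ and additivity of the volume.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose that $W$ vanishes on $B(D)$ and is invariant under the identity component of $\operatorname{Aut}(S,D)$. Then $\rk(W|_D)=\sum_e\rk(W|_e)$, the sum being over the lines $e\subset D$.
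\end{lemma}
\begin{proof}
We may assume that $D$ contains at least two lines. For each line $e$, consider the sections of $M|_e$ vanishing at its two corners. It suffices to find a torus in $\operatorname{Aut}(S,D)$ which acts on these spaces with pairwise disjoint sets of weights. This is clear if $(S,D)$ is toric.

A plane cycle with two lines is toric, and the Veronese surface has no lines. On a scroll resolved by $\mathbb F_n$, a cycle containing two fibers is toric. In the remaining case $D$ consists of a fiber $f$, a directrix line $\sigma$ with $\sigma^2=-n$, and an irreducible curve $C\in|\sigma+(n+1)f|$.

Take affine coordinates $(x,z)$ with $f=\{x=0\}$, $\sigma=\{z=\infty\}$, and $C\cap\sigma$ lying over $x=\infty$. Then $C$ is the graph of a polynomial of degree $n+1$. After an automorphism it is $z=x^{n+1}$. The action $(x,z)\mapsto(cx,c^{n+1}z)$ preserves $D$. At the corner $\sigma\cap f$ it acts on the two lines with weights of opposite signs, as required.
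\end{proof}

\subsection{Rounding}
Let $\Lambda=H^0(\sM)$ be as in Theorem \ref{thm:level}; see Proposition \ref{prop:eta}. Put
\[
\Gamma=\{\sigma\in H^0(X,L)\mid v_\sM(\sigma^\nu)\ge0\text{ for all }v\in\Sk\}.
\]
The condition can be tested on the components of the central fiber of $\sM$. After a base change of degree $\nu$, the module $\Gamma$ is a lattice, and
\begin{equation}\label{eq:primitive}
\min_{v\in\Sk}v_\sM(\sigma^\nu)=0\qquad\text{for every primitive }\sigma\in\Gamma.
\end{equation}
Apply Theorem \ref{thm:divmodel} to a general $\sigma_0\in\Gamma$. We get a Calabi--Yau model $(\sX,\sL)$ of $(X,L)$. By \eqref{eq:general} and \eqref{eq:sections} we have $H^0(\sL)=\Gamma$. On $\Sk$,
\[
v_\sM=v_{\sL^\nu}+a(v),\qquad a(v)=v_\sM(\sigma_0^\nu)\ge0.
\]
So $\Lambda_0=H^0(\sL^\nu)$ is contained in $\Lambda$. Choose a basis $s_i$ of $\Lambda_0$ and numbers $w_i\ge0$ such that the $t^{-w_i}s_i$ form a basis of $\Lambda$. Put $w=\sum w_i$. Our goal is to prove that $w=0$.

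Let $X_0$ be the central fiber of $\sX$. We write $L,M$ also for the restrictions of $\sL,\sL^\nu$ to $X_0$, and $\ov s$ for the restriction of a section $s$. Let $\mathcal B$ be the set of strata of $X_0$ on which every $\ov s_i$ with $w_i>0$ vanishes identically. A stratum contained in a member of $\mathcal B$ belongs to $\mathcal B$.

For the normalization $S$ of a component of $X_0$, let $D$ be the conductor and $\wt S$ the minimal resolution. The crepant pull-back of $(S,D)$ is $(\wt S,\wt D)$, where $\wt D$ is a nodal anticanonical curve or is empty.

\begin{lemma}\label{lem:strata}
The following hold.
\begin{enumerate}
\item Every stratum of dimension $0$ belongs to $\mathcal B$.
\item A stratum of dimension $1$ not in $\mathcal B$ is the image of exactly two components of the conductor. Both are smooth rational curves of $L$-degree $1$.
\item If a component is not in $\mathcal B$, then either $L$ embeds its normalization $S$ as a surface of minimal degree, or $\wt S$ is a $\PP^1$-bundle over an elliptic curve and $L$ has degree $1$ on the fibers.
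\end{enumerate}
\end{lemma}
\begin{proof}
We first show that no non-zero section of $L$ on $X_0$ vanishes on all members of $\mathcal B$. Lift such a section to a primitive $\sigma\in\Gamma$, and let $v\in\Sk$. If the center of $v$ is in $\mathcal B$, then $v_\sL(\sigma)>0$. Otherwise $v_{\sL^\nu}(s_i)=0$ for some $i$ with $w_i>0$, and $t^{-w_i}s_i\in\Lambda$ gives $a(v)\ge w_i$. In both cases $v_\sM(\sigma^\nu)=\nu v_\sL(\sigma)+a(v)>0$. This contradicts \eqref{eq:primitive}.

Let $T\notin\mathcal B$ be a stratum, and consider a section of $L|_T$ vanishing on the smaller strata. It extends by zero over the strata not containing $T$, and then lifts to $X_0$ by \eqref{eq:vanishing}. The lift vanishes on all members of $\mathcal B$. So every such section is zero. This proves (1).

Let $T$ be a curve. Each component of the normalized conductor is an elliptic curve, or a $\PP^1$ with two marked points lying over strata of dimension $0$. The normalization of $T$ is obtained either by identifying two such components, or by dividing one by an involution. The involution changes the sign of the residue of $\Omega$. On $\PP^1$ this residue is a multiple of $dz/z$, so the involution is $z\mapsto c/z$, and it exchanges the marked points. Thus the normalization of $T$ is elliptic, or rational with at most one marked point, unless it comes from two copies of $\PP^1$. An ample line bundle has a non-zero section vanishing at the marked points, except in this last case with degree $1$. Such a section descends to $T$ by seminormality. This proves (2).

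Let $T$ be a component. Then $H^0(\wt S,K_{\wt S}+L)=H^0(\wt S,L-\wt D)=0$. By Kawamata--Viehweg vanishing,
\[
\chi(\cO_{\wt S})+\tfrac12L\cdot(K_{\wt S}+L)=0.
\]
If $\wt D$ were empty, $X_0$ would have no stratum other than itself, and $H^0(X_0,L)\neq0$ would give a contradiction. So $\wt S$ is birationally ruled, over a curve of genus at most $1$.

If $K_{\wt S}+L$ were nef, both terms above would vanish, and $K_{\wt S}+L\equiv0$ by the Hodge index theorem. Then $\wt S$ would be rational, contradicting $\chi(\cO_{\wt S})=0$. So $K_{\wt S}+L$ is negative on an extremal ray. No $(-1)$-curve has $L$-degree $0$. Hence either $\wt S=\PP^2$ and $L$ has degree at most $2$, or $\wt S$ is a $\PP^1$-bundle with fibers of degree $1$. This proves (3).
\end{proof}

\subsection{Two estimates}
For each normalized component $S$, let $\Sigma_S$ be the set of monomial valuations of $\mathbb C(S)$ with log discrepancy $0$ for $(S,D)$. It is stable under scaling and contains the trivial valuation. For $u\in\Sigma_S$ put
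\[
\varphi(u)=\max_i\bigl(w_i-u(\ov s_i|_S)\bigr).
\]
Since $u(\ov\sigma_0^{\,\nu})=0$, we have $\varphi\ge0$. For $x\ge0$ and $k\geq1$ define
\begin{equation}\label{eq:filtration}
F^x_{S,k}=\{s\in H^0(S,M^k)\mid u(s)+k\varphi(u)\ge x\text{ for all }u\in\Sigma_S\}.
\end{equation}
These filtrations are multiplicative, and vanish for $x>k\max w_i$. They are invariant under the identity component of $\operatorname{Aut}(S,D)$, which fixes $\Sigma_S$ pointwise. Put
\[
\vol_S=\liminf_{k\to\infty}k^{-3}\int_0^\infty\dim F^x_{S,k}\,dx.
\]

If the center of $u$ lies over a member of $\mathcal B$, then $\varphi(cu)=0$ for $c\gg0$. Hence
\begin{equation}\label{eq:vanishB}
\text{for $x>0$, the sections in $F^x_{S,k}$ vanish on all such centers.}
\end{equation}

\begin{lemma}\label{lem:upper}
We have $w\le\sum_S\vol_S$.
\end{lemma}
\begin{proof}
For $x>0$ let $F^x$ be the span of the $\ov s_i$ with $w_i\ge x$. Then $w=\int_0^\infty\dim F^x\,dx$, and $F^x$ restricts on $S$ to a subspace of $F_S^x:=F^x_{S,1}$. Restricting first to the strata of dimension $1$, we get
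\[
\dim F^x\le\sum_S\dim F_S^x(-D)+\sum_{T\notin\mathcal B,\ \dim T=1}\rk(F^x|_T).
\]
Only the components not in $\mathcal B$ contribute to the first sum. By Lemma \ref{lem:strata}, each $T$ in the second sum is the image of two lines, lying on cycles in such components. By \eqref{eq:vanishB} and Lemma \ref{lem:split} we conclude that
\[
\dim F^x\le\sum_{S\notin\mathcal B}\rho(F_S^x).
\]
Here $\rho(F^x_S)=\dim F^x_S$ if $\wt D$ is smooth. It remains to show that $\int_0^\infty\rho(F_S^x)\,dx\le\vol_S$. There are three cases.

\emph{$S$ has minimal degree and $\wt D$ is singular.} This follows from Lemma \ref{lem:mindeg} and \eqref{eq:vanishB}. The filtration generated by $F_{S}$ is contained in \eqref{eq:filtration}, so its volume is at most $\vol_S$.

\emph{$S$ has minimal degree and $\wt D$ is smooth.} Then $\Sigma_S$ consists of the multiples of $\ord_{\wt D}$. So $F^x_{S,k}=H^0(\wt S,M^k(-j\wt D))$ for some $j=j(x,k)$, and $j\ge1$ if $x>0$. Replace $\wt D$ in this formula by a toric boundary of $\wt S$. The two divisors are linearly equivalent, so we obtain a multiplicative filtration with the same dimensions. Lemma \ref{lem:mindeg} applies to it.

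\emph{$\wt S$ is an elliptic scroll.} Then $\wt D$ is the union of two disjoint sections, both lying over members of $\mathcal B$. The space $H^0(S,M^k)$ is graded by $j=0,\dots,k\nu$, and the $j$-th piece vanishes to orders $j$ and $k\nu-j$ along these sections. For $0<j<k\nu$ this piece has dimension $k\,r(j/k)$, where $r$ is affine and non-negative on $[0,\nu]$. By \eqref{eq:filtration} its weight is $k\psi(j/k)$, for a concave function $\psi$ on $[0,\nu]$. By \eqref{eq:vanishB}, $\psi(0)=\psi(\nu)=0$. Let $\psi_1\le\psi$ be the linear interpolation of $\psi$ at the integers. Since $r$ is affine,
\[
\int_0^\infty\dim F^x_S\,dx=\sum_{j=1}^{\nu-1}r(j)\psi(j)=\int_0^\nu r\psi_1\le\int_0^\nu r\psi=\vol_S.\qedhere
\]
\end{proof}

For rational $y\in[0,1]$ let $\Lambda_y=\bigoplus_iO\,t^{-yw_i}s_i$, so that $\Lambda_1=\Lambda$. The function $\ell(\Lambda_y)$ is convex and non-negative, and it vanishes at $y=0$ and $y=1$. So it vanishes identically. By Proposition \ref{prop:eta}, $\Lambda_y=H^0(\sM_y)$ for a Calabi--Yau model $\sM_y$. As in \eqref{eq:index}, write
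\begin{equation}\label{eq:alpha}
[H^0(\sM_y^k):H^0(\sL^{k\nu})]=\alpha_yk^3+\beta_yk,\qquad\text{so that}\quad\alpha_y+\beta_y=yw.
\end{equation}

\begin{lemma}\label{lem:lower}
We have $\liminf_{y\to0}\alpha_y/y\ge\sum_S\vol_S$.
\end{lemma}
\begin{proof}
Write $v(s)$ for valuations computed with powers of $\sL$. On $\Sk$ we have $v_{\sM_y}=v_{\Lambda_y}$, so
\[
v_{\sM_y^k}(s)=v(s)+ka_y(v),\qquad a_y(v)=\max_i\bigl(yw_i-v(s_i)\bigr)\ge0.
\]
In particular $H^0(\sL^{k\nu})\subset H^0(\sM_y^k)$.

Fix $k$ and a rational $x>0$. Take a section in $F^x_{S,k}$ which vanishes on $\wt D$. It extends by zero to a section $\ov s$ on $X_0$, vanishing on every stratum other than the image of $S$. Lift it to $s\in H^0(\sL^{k\nu})$. We claim that
\begin{equation}\label{eq:lift}
t^{-yx}s\in H^0(\sM_y^k)\qquad\text{if }yx<\tfrac13.
\end{equation}
By \eqref{eq:sections}, we must check that $v(s)+ka_y(v)\ge yx$ for all $v\in\Sk$. We may assume that $v(s)<yx$.

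Take a semistable model $\sY$ dominating $\sX$; after a base change we may assume that its central fiber is $t=0$. Then $v$ is monomial with respect to at most three components $Y_j$ with $A_j=0$, and its weights have sum $1$. One of these components, say $Y_1$, has weight at least $\frac13$. Let $u'$ be the monomial valuation on $Y_1$ given by the other weights.

As $v(s)<\frac13$, the monomials computing $v(s)$ do not involve the equation of $Y_1$. So $s|_{Y_1}\ne0$ and $v(s)=u'(s|_{Y_1})$. The image of $Y_1$ in $X_0$ is a stratum on which $\ov s$ does not vanish. Hence $Y_1$ is birational to $S$, and $u=u'/y$ belongs to $\Sigma_S$ by adjunction. We also have $v(s_i)\le u'(s_i|_{Y_1})$ for all $i$. Therefore
\[
v(s)+ka_y(v)\ge y\bigl(u(\ov s)+k\varphi(u)\bigr)\ge yx.
\]
This proves \eqref{eq:lift}.

The sections vanishing on $\wt D$ have codimension $O(k)$ in $H^0(S,M^k)$, and the weights are $O(k)$. For each $S$ choose a basis of these sections adapted to \eqref{eq:filtration}. Their lifts form part of a basis of $H^0(\sL^{k\nu})$. By \eqref{eq:lift}, for fixed $k$ and small $y$,
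\[
\alpha_yk^3+\beta_yk\ge y\Bigl(\sum_S\int_0^\infty\dim F^x_{S,k}\,dx-Ck^2\Bigr),
\]
with $C$ independent of $k$ and $y$. Substitute $\beta_y=yw-\alpha_y$ and divide by $y(k^3-k)$. Now let $y\to0$, and then $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:level}}
Suppose that $w>0$. By \eqref{eq:hxi} and \eqref{eq:alpha},
\[
h_\xi(\Lambda_y)-h_\xi(\Lambda_0)=6\alpha_y-\frac{3M^2}Nyw=6\Bigl(\alpha_y-\bigl(1-\tfrac2N\bigr)yw\Bigr).
\]
Lemmas \ref{lem:upper} and \ref{lem:lower} give $\liminf_{y\to0}\alpha_y/y\ge w$. So the right side is positive for small $y>0$. By convexity (H1), $h_\xi(\Lambda)>h_\xi(\Lambda_0)$. Since $\ell(\Lambda_0)=0$, this contradicts the minimality of $\Lambda$. Hence $w=0$ and $\Lambda=H^0(\sL^\nu)$.\qed

\section{Proof of the main result}\label{sec:proof}
\subsection{Proof of Item (i)}
Let $Q=\sP\gquot_\eta G$, a normal projective variety. By Lemma \ref{lem:inj} and Corollary \ref{cor:stable}, the variety $\Proj R(\sP,\eta)$ is birational to $U$, and its general point is stable. So $Q$ is birational to $U/G=\sF^\circ$.

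For sufficiently divisible $n$, an invariant section of $n\eta$ descends to a section of $\lambda^n$ on $\sF^\circ$, by \eqref{eq:relation}. Consider an arc $\Spec O\to\sF^*$ with generic point in $\sF^\circ$, and lift it to $X\in U(K)$. The minimum of $h_\eta$ is $0$, and heights are measured with the generator $\Omega$ of the pull-back of $\lambda$. By (H2), every invariant is regular on the arc, and some invariant does not vanish at its closed point.

Since $\sF^*$ is normal, the invariants therefore extend to sections of $\lambda^n$ on $\sF^*$ without common zeros. They define a birational morphism $\sF^*\to Q$, under which the ample class of $Q$ pulls back to $\lambda$. As $\lambda$ is ample, this morphism is finite. It is an isomorphism because $Q$ is normal.\qed

\subsection{Proof of Item (iii)}
Choose $\epsilon_0$ such that the semistable locus of $\wh H=\eta+\epsilon\xi$ is constant for $0<\epsilon<\epsilon_0$. Since $J_\lambda(X)$ is stable for $X\in U$, the points of $U$ are stable for $\wh H$.

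By (H2), a lattice has $\wh H$-semistable reduction if and only if it minimizes $h_\eta+\epsilon h_\xi$ for all these $\epsilon$, and such lattices exist. Equivalently, it has $\ell=0$ and minimizes $h_\xi$ subject to this condition. By Theorem \ref{thm:level} and \eqref{eq:hgamma}, these lattices are exactly the $H^0(\sL^\nu)$ with $\gamma(\sL)$ minimal. This proves the first two assertions.

Let $\nu\ge13$. For a Calabi--Yau model, $\sL^4$ is globally generated. By \eqref{eq:vanishing}, $\sL^{\nu-4}$ is $0$-regular with respect to $\sL^4$ on the central fiber. Hence $\sL^\nu$ is relatively very ample.

In the normalization of the closure of $U$ in the Hilbert scheme, let $\mathcal H$ be the open set of linearly normal, non-degenerate slc surfaces with trivial canonical bundle and $H^1(\cO)=0$. The general hyperplane section of such a surface is stable. So the construction of Subsection \ref{ss:cov} extends $J_\lambda$ and $J_\kappa$ to morphisms on $\mathcal H$, and \eqref{eq:relation} holds there. The resulting map $\mathcal H\to\sP$ is birational. It is quasi-finite, since a reduced surface is determined by its Chow form. By Zariski's main theorem it is an open immersion.

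Every semistable point of $\sP$ is the limit of an arc from $U$. The lattice defining this arc is $H^0(\sL^\nu)$ for a $\gamma$-minimal model, whose central fiber is then the flat limit. Hence $\sP^{ss}(\wh H)\subset\mathcal H$, and it parametrizes these central fibers.

By \eqref{eq:relation}, $\wh H$ agrees on $\mathcal H$ with a combination of $\eta,\xi,\zeta$ in which all coefficients are positive. So $\wh H$ is ample on $\mathcal H$. The birational morphism $\sP\to\Proj R(\sP,\wh H)$ is therefore an isomorphism over the semistable locus, and $\sP^{ss}(\wh H)\to\wh\sF$ is a good quotient.\qed

\subsection{Proof of Item (ii)}
Independence of $\epsilon$, and the morphism $\wh\sF\to\sF^*$, come from the chamber decomposition and Item (i).

Consider an arc from $\sF^\circ$ to a point of $\sF$. It has a Calabi--Yau model whose central fiber is the corresponding $ADE$ surface. The skeleton is one point, so this model is unique up to scaling $\sL$. By the remark after Lemma \ref{lem:heights}, the limit of the arc in $\wh\sF$ depends only on that surface. So the fibers of $\wh\sF\to\sF^*$ over $\sF$ are points. By Zariski's main theorem the morphism is an isomorphism over $\sF$.

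To compare two exponents, write $\wh\sF_\nu$ for the quotient. Both $\wh H$ and $\eta$ descend to it. Hence $\xi$ descends to a $\QQ$-line bundle $\xi_\nu$, which is ample over $\sF^*$. Put
\[
\gamma_\nu=\frac N{2\nu^3}\bigl(\xi_\nu-7d\nu^2\lambda\bigr).
\]
Let $Z$ be a smooth projective variety with birational morphisms to $\wh\sF_\nu$ and $\wh\sF_{\nu'}$. Let $C\subset Z$ be a curve meeting the open sets $\sF^\circ$ for both exponents. After a finite cover, $C$ carries a family $\pi\colon(\sX,\sL)\to C$ which is a $\gamma$-minimal Calabi--Yau model at every point. By Item (iii), this one family gives semistable reductions for both exponents.

By Lemma \ref{lem:stable}, \eqref{eq:classes} and \eqref{eq:grr},
\begin{equation}\label{eq:degree}
\deg_C\xi_\nu=\nu^3\sL^3+2M^2\deg\lambda-\frac{3M^2}N\deg\pi_*\sL^\nu=\frac{2\nu^3}N\gamma(\sX/C)+7d\nu^2\deg\lambda.
\end{equation}
Thus $\deg_C\gamma_\nu=\gamma(\sX/C)=\deg_C\gamma_{\nu'}$. Such curves span $N_1(Z)$, so $\gamma_\nu$ and $\gamma_{\nu'}$ are numerically equivalent on $Z$.

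A curve in $Z$ is contracted in $\wh\sF_\nu$ if and only if $\lambda$ and $\gamma_\nu$ both have degree $0$ on it. Hence the two morphisms from $Z$ contract the same curves. Their targets are normal, so $\wh\sF_\nu\cong\wh\sF_{\nu'}$.\qed

\subsection{Proof of Item (iv)}
The hypothesis holds for quartics by \cite{Mum1}, and for $\nu\gg0$ by \cite{Don} and openness of stability. A general $X$ is then stable for both $\zeta$ and $\wh H$, hence for every $\theta$. So all $\gM(\theta)$ are birational to $\sF^\circ$. The variety $\Proj R(\sP,\zeta)$ is the normalization of the closure of $U$ in $\Chow$, which identifies $\gM(0)$. The chamber decomposition gives the critical values and the diagram.

Let $\nu\ge13$. For $\theta$ in the last chamber, the lattices with semistable reduction are those which minimize $h_\zeta$ among the minimizers of $h_{\wh H}$. The latter all have reduction in $\mathcal H$, where \eqref{eq:relation} holds. So they all have the same Chow height. Hence the two semistable loci coincide, and so do their good quotients.\qed

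\section{The Chow quotients}\label{sec:chow}
By \eqref{eq:relation} and \eqref{eq:degree}, the Chow polarization restricts on $\sF^\circ$ to a positive multiple of
\[
\lambda+\frac{2\nu}{3d(d\nu^2+2)}\,\gamma.
\]
So the polarizations of the models $\gM(\theta)$ run along a segment in the plane spanned by $\lambda$ and $\gamma$. This segment shrinks to $\lambda$ as $\nu\to\infty$, and $\wh\sF$ is the model next to its end point. The following result says that $\wh\sF$ is the only possible source of slc Chow limits.

\begin{corollary}\label{cor:chow}
Let $X\in U(K)$. Suppose that it has a flat limit $X_0\subset\PP^{N-1}$ which is Chow semistable and slc, with trivial canonical bundle, and which is embedded by a complete linear system. Then the family is $(\sX,\sL^\nu)$ for a $\gamma$-minimal Calabi--Yau model $(\sX,\sL)$ of $(X,L)$. In particular its limit in $\wh\sF$ is represented by $X_0$.
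\end{corollary}
\begin{proof}
The family is a Calabi--Yau model of $(X,M)$; let $\Lambda$ be its lattice. Let $\Lambda'=H^0(\sM')$ come from any Calabi--Yau model, and let $\mathscr N'$ be the line bundle generated by $\Lambda'$ on a resolution. The Chow height of $\Lambda'$ is given by the formula in \eqref{eq:hxi}, with $\mathscr N'$ in place of $\sM'$ \cite{Zha,WX}. Both bundles are nef, and $\sM'-\mathscr N'$ is effective and vertical. So, with compatible normalizations, $h_\zeta(\Lambda')\le h_\xi(\Lambda')$, and equality holds when $\sM'$ is globally generated. By (H2),
\[
h_\xi(\Lambda)=h_\zeta(\Lambda)\le h_\zeta(\Lambda')\le h_\xi(\Lambda').
\]
Now apply Theorem \ref{thm:level} and \eqref{eq:hgamma}.
\end{proof}

\begin{remark}
The stabilization of the Chow quotients is thus reduced to potential stability. Let $\nu\geq13$, and suppose that every Chow semistable limit is a surface as in Corollary \ref{cor:chow}. Then $\zeta$ and $\wh H$ have the same minimizers, so $\gM(0)=\wh\sF$. We do not know whether this hypothesis holds for $\nu\gg0$. For canonically polarized varieties, asymptotically Chow semistable limits need not exist \cite{WX}.
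\end{remark}

\begin{thebibliography}{BFMT}
\bibitem[AE]{AE} V. Alexeev and P. Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. 198 (2023).
\bibitem[AET]{AET} V. Alexeev, P. Engel and A. Thompson, \emph{Stable pair compactification of moduli of K3 surfaces of degree 2}, J. Reine Angew. Math. 799 (2023).
\bibitem[Amb]{Amb} F. Ambro, \emph{Ladders on Fano varieties}, J. Math. Sci. 94 (1999).
\bibitem[ABB+]{ABB} K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu and X. Wang, \emph{Moduli of boundary polarized Calabi--Yau pairs}, arXiv:2307.06522.
\bibitem[ADL]{ADL} K. Ascher, K. DeVleming and Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. 232 (2023).
\bibitem[BFMT]{BFMT} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.
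\bibitem[BL]{BL} H. Blum and Y. Liu, \emph{Good moduli spaces for boundary polarized Calabi--Yau surface pairs}, arXiv:2407.00850.
\bibitem[CH]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 21 (1988).
\bibitem[DH]{DH} I. Dolgachev and Y. Hu, \emph{Variation of geometric invariant theory quotients}, Publ. Math. IH\'ES 87 (1998).
\bibitem[Don]{Don} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
\bibitem[FR]{FR} G. Farkas and R. Rim\'anyi, \emph{Quadric rank loci on moduli of curves and K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Fuj]{Fuj} O. Fujino, \emph{Fundamental theorems for semi log canonical pairs}, Algebr. Geom. 1 (2014).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
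\bibitem[Laz]{Laz} R. Laza, \emph{The KSBA compactification for the moduli space of degree two K3 pairs}, J. Eur. Math. Soc. 18 (2016).
\bibitem[LO1]{LO1} R. Laza and K. O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. 155 (2019); arXiv:1607.01324.
\bibitem[LO2]{LO2} R. Laza and K. O'Grady, \emph{GIT versus Baily--Borel compactification for K3's which are double covers of $\PP^1\times\PP^1$}, arXiv:1801.04845.
\bibitem[Li]{Li} Z. Li, \emph{Chow stability of polarized K3 surfaces with ADE singularities}, arXiv:2611.17901.
\bibitem[Loo]{Loo} E. Looijenga, \emph{Compactifications defined by arrangements, II}, Duke Math. J. 119 (2003).
\bibitem[Mum1]{Mum1} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).
\bibitem[Mum2]{Mum2} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
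\bibitem[MN]{MN} M. Musta\c t\u a and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).
\bibitem[Nam]{Nam} Y. Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. 52 (1973).
\bibitem[NX]{NX} J. Nicaise and C. Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).
\bibitem[Sha]{Shah} J. Shah, \emph{A complete moduli space for K3 surfaces of degree 2}, Ann. of Math. 112 (1980).
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Extending polarizations on families of K3 surfaces}, in: The birational geometry of degenerations, Progr. Math. 29, Birkh\"auser, 1983.
\bibitem[Tha]{Tha} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Vie]{Vie} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.
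\bibitem[WX]{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).
\bibitem[Zha]{Zha} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compos. Math. 104 (1996).
\end{thebibliography}
\end{document}
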